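\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\rmax}{rmax}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\title{The ergodic dimension of hyperbolic lattices}
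\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every lattice in $\SU(n,1)$ has ergodic dimension exactly $n$, and that lattices in $\SO(4,1)$ and $\SO(5,1)$ have ergodic dimension $2$ and $3$. The previous upper bound, which Conley, Gaboriau, Marks, and Tucker-Drob obtained from measurable one-ended spanning forests, was one less than the real dimension of the symmetric space. The complex case follows from a measurable version of the Andreotti--Frankel theorem.
\end{abstract}

\maketitle

\section{Introduction and main results}

Measured combinatorics asks which structures can be placed on the orbits of a group action in a measurable way. The best understood such structures are trees. A countable group is \textbf{treeable} if it has a free probability measure preserving (pmp) action whose orbits can be measurably turned into trees. Many groups are not treeable, and Gaboriau \cite{Gab02} proposed to quantify the failure by allowing contractible complexes of higher dimension.

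\begin{definition}\label{def:edim}
Let $\Gamma$ be a countable group. A \textbf{measurable $\Gamma$-complex} consists of a pmp action of $\Gamma$ on a standard probability space $(X,\nu)$, a countable set $\mathcal V$ on which $\Gamma$ acts freely, and simplicial complexes $(K_x)_{x\in X}$ with vertices in $\mathcal V$, such that $K_{\gamma x}=\gamma K_x$ and $\{x:\sigma\in K_x\}$ is measurable for every finite $\sigma\subseteq\mathcal V$. The \textbf{ergodic dimension} $\edim(\Gamma)$ is the least $q$ for which there is a measurable $\Gamma$-complex with $K_x$ contractible and of dimension at most $q$ for a.e.\ $x$.
\end{definition}

Ergodic dimension is an invariant of measure equivalence, and an infinite group is treeable exactly when it has ergodic dimension $1$. It can be much smaller than the usual geometric dimension. For instance, it equals $1$ for every infinite amenable group, by the hyperfiniteness theorem of Ornstein and Weiss \cite{OW80}. Lower bounds come from $\ell^2$-Betti numbers.

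The main source of upper bounds has been the theory of one-ended spanning trees. Such trees exist in one-ended hyperfinite graphs, by Tim\'ar \cite{Tim19} and Conley, Gaboriau, Marks, and Tucker-Drob \cite{CGMT} in the pmp setting, and by Bowen, Gir\~ao, Jard\'on-S\'anchez, and Terlov \cite{BGJT} for arbitrary measures. Without hyperfiniteness, \cite{CGMT} constructs one-ended spanning \emph{forests}. A one-ended forest in the dual graph of a triangulated manifold is a recipe for collapsing all top-dimensional cells. This shows that the fundamental group of a closed aspherical $d$-manifold, $d\geq2$, has ergodic dimension at most $d-1$, which is sharp for hyperbolic surfaces and hyperbolic $3$-manifolds.

In higher dimensions a large gap remains, since $\ell^2$-Betti numbers do not obstruct going down to $d/2$. To our knowledge, the best bounds for a lattice $\Gamma$ in $\SU(n,1)$ were $n\leq\edim(\Gamma)\leq 2n-1$. Our main result closes this gap for every $n$.

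\begin{theorem}\label{thm:complex}
Every lattice in $\SU(n,1)$ has ergodic dimension $n$. More generally, every lattice in $\SU(n_1,1)\times\dots\times\SU(n_r,1)$ has ergodic dimension $n_1+\dots+n_r$.
\end{theorem}

For $n=1$ this is the treeability of surface groups. For real hyperbolic lattices we settle the first two open dimensions and improve the upper bound in all higher ones.

\begin{theorem}\label{thm:real}
If $d\geq4$ and $\Gamma$ is a lattice in $\SO(d,1)$, then $\lceil d/2\rceil\leq\edim(\Gamma)\leq d-2$. In particular, $\edim(\Gamma)=2$ for $d=4$ and $\edim(\Gamma)=3$ for $d=5$.
\end{theorem}

Andreotti and Frankel \cite{AF59} proved that a Stein manifold of complex dimension $n$ has the homotopy type of an $n$-dimensional complex. We derive Theorem~\ref{thm:complex} from a measurable counterpart for closed manifolds.

\begin{theorem}\label{thm:AF}
Let $M$ be a closed connected aspherical complex manifold of complex dimension $n$ that admits a holomorphic map with finite fibers to a complex torus. Then $\edim(\pi_1M)\leq n$.
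\end{theorem}

The upper bounds pass to discrete subgroups of infinite covolume, with no finiteness assumption.

\begin{cor}\label{cor:discrete}
Every discrete subgroup of $\SU(n,1)$ has ergodic dimension at most $n$, and every discrete subgroup of $\SO(4,1)$ has ergodic dimension at most $2$.
\end{cor}

Like the constructions of one-ended trees in hyperfinite graphs, our proofs work one finite piece at a time along a hyperfinite exhaustion. Our groups are not amenable, so we exhaust an abelian quotient instead. Several ingredients come from earlier work. Ball quotients that immerse in complex tori are due to Eyssidieux \cite{Eys18} and were used by Llosa Isenrich and Py \cite{LP24} to study finiteness properties. Nested squares were combined with Runge approximation in Weiss's construction of measurable entire functions \cite{Wei97}. In the real case we use the fibering method of Jankiewicz, Norin, and Wise \cite{JNW21}, and cutting along $3$-dimensional walls parallels the proof by Davis and Okun \cite{DO01} of the Singer conjecture for right-angled Coxeter groups in dimension $4$.

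\subsection*{Organization}
Section~\ref{sec:basic} collects definitions and known facts. Section~\ref{sec:proof} states four propositions, deduces Theorems~\ref{thm:complex}, \ref{thm:real}, and~\ref{thm:AF} from them, and then proves them in Sections~\ref{sec:odometer}--\ref{sec:trees}. Section~\ref{sec:discrete} proves Corollary~\ref{cor:discrete} and records what remains open.

\section{Basic definitions}\label{sec:basic}

\subsection{Topology}

Let $L$ be a simplicial complex and $g\colon S\to L$ a simplicial map from a triangulated $(j-1)$-sphere. The simplicial mapping cone $L\cup C(g)$ is a simplicial complex containing $L$ as a subcomplex, with finitely many new simplices, all of dimension at most $j$. It is homotopy equivalent to $L\cup_gD^j$ relative to $L$; see the proof of \cite[Theorem 2C.5]{Hat02}. By simplicial approximation, every map $S^{j-1}\to L$ is homotopic to such a $g$. Thus cells can be attached to $L$ without subdividing $L$.

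\begin{definition}
An inclusion of spaces $A\subseteq B$ is a \textbf{$q$-extension} if every homotopy equivalence $L\to A$ from a finite simplicial complex $L$ extends to a homotopy equivalence $L'\to B$, where $L'$ is a finite simplicial complex containing $L$ as a subcomplex and all simplices of $L'$ outside $L$ have dimension at most $q$.
\end{definition}

A composition of $q$-extensions is a $q$-extension.

\begin{lemma}\label{lem:cells}
Suppose that $A'$ is obtained from $A$ by successively attaching finitely many cells of dimension at most $q$, and that the inclusion $A\subseteq B$ extends to a homotopy equivalence $A'\to B$. Then $A\subseteq B$ is a $q$-extension.
\end{lemma}

\begin{proof}
It suffices to treat $B=A\cup_\alpha D^j$ with $j\leq q$. Given a homotopy equivalence $h\colon L\to A$, choose a simplicial $g\colon S\to L$ with $h\circ g\simeq\alpha$. By \cite[Lemmas 3.6 and 3.7]{Mil63}, $h$ extends to a homotopy equivalence $L\cup_gD^j\to B$. Take $L'=L\cup C(g)$.
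\end{proof}

We write \textbf{psh} for plurisubharmonic. An \textbf{exhaustion} is a real function with compact sublevel sets. On a complex $n$-manifold, a nondegenerate critical point of a smooth strictly psh function has index at most $n$. Indeed, a real subspace of larger dimension contains a complex line, and the Hessian has positive trace on that line.

\subsection{Measured group theory}

Definition~\ref{def:edim} agrees with \cite[D\'efinitions 3.18 and 6.4]{Gab02}. The action on $X$ can be made free by taking its product with a free action. Conversely, a fundamental domain for the vertices of a complex in Gaboriau's sense splits into countably many partial sections over $X$, which names the vertices by elements of $\Gamma\times\N$.

We use the following facts, where $\beta_i$ denotes the $i$-th $\ell^2$-Betti number.
\begin{enumerate}
\item[(E1)] Ergodic dimension does not increase on passing to a subgroup, and is invariant under measure equivalence \cite{Gab02}. In particular, it is the same for all lattices in a given Lie group, and is unaffected by passing to a finite index subgroup or dividing by a finite normal subgroup.
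\item[(E2)] If $\beta_i(\Gamma)\neq0$, then $\edim(\Gamma)\geq i$ \cite{Gab02}.
\item[(E3)] If $\edim(\Gamma)\leq q$ and a subgroup $\Lambda\leq\Gamma$ has $\beta_q(\Lambda)\neq0$, then $\beta_q(\Gamma)\neq0$ \cite{Gab21}.
\item[(E4)] If $\Gamma$ is the fundamental group of a closed real or complex hyperbolic manifold of real dimension $d$, then $\beta_i(\Gamma)\neq0$ if and only if $2i=d$ \cite{Bor85}.
\end{enumerate}

\section{Proofs of the main theorems}\label{sec:proof}

We begin with an outline. A map from a closed aspherical manifold to a torus determines a $\Z^k$-cover, which we cut into compact pieces along a random dyadic grid. We then glue the pieces back together one scale at a time. If each gluing only adds cells of dimension at most $q$, the limit is an invariant random $q$-dimensional model of the cover, and it lifts to a contractible complex.

To make this precise, let $M$ be a closed connected manifold and $f\colon M\to\R^k/\Z^k$ a continuous map. Set
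\[
V:=\{(y,z)\in M\times\R^k : f(y)=z\bmod\Z^k\},\qquad F(y,z):=z.
\]
Then $V$ is a possibly disconnected covering space of $M$. The group $\Z^k$ acts on $V$ by translating the second coordinate, which we write additively, and $F\colon V\to\R^k$ is proper and equivariant.

\begin{definition}
A \textbf{$q$-tower} for $f$ is a sequence of compact sets $W_m\subseteq V$, $m\geq0$, such that
\begin{enumerate}
\item[(T1)] $F^{-1}([1,2^m-1]^k)\subseteq W_m\subseteq F^{-1}([0,2^m)^k)$;
\item[(T2)] $\emptyset\subseteq W_0$ is a $q$-extension, and for every $m$ the set $W_m^+:=\bigsqcup_{\eps\in\{0,1\}^k}(W_m+2^m\eps)$ is contained in $W_{m+1}$, this inclusion being a $q$-extension.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:odometer}
If $M$ is aspherical and $f$ has a $q$-tower, then $\edim(\pi_1M)\leq q$.
\end{prop}

The next two propositions supply the towers.

\begin{prop}\label{prop:stein}
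Let $M$ be a closed connected complex $n$-manifold and $f\colon M\to\C^g/\Lambda$ a holomorphic map to a complex torus with finite fibers. Identify $(\C^g,\Lambda)$ with $(\R^{2g},\Z^{2g})$ by a real linear map. Then $f$ has an $n$-tower.
\end{prop}

\begin{prop}\label{prop:120}
There is a closed hyperbolic $4$-manifold with a map to a torus that has a $2$-tower.
\end{prop}

The last proposition lets us go up from dimension $4$.

\begin{prop}\label{prop:trees}
Let a countable torsion-free group $\Gamma$ act without inversions on a countable tree. If all edge stabilizers have ergodic dimension at most $q$ and all vertex stabilizers have ergodic dimension at most $q+1$, then $\edim(\Gamma)\leq q+1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:AF}]
Combine Propositions~\ref{prop:odometer} and~\ref{prop:stein}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By (E1) it is enough to treat one lattice. For every $n$ there is a closed quotient of the complex ball $\mathbb B^n$ whose Albanese map is an immersion \cite{Eys18,LP24}. We recall the argument.

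By Kazhdan \cite{Kaz77}, there is a torsion-free cocompact arithmetic lattice $\Gamma_0<\mathrm{PU}(n,1)$ with positive first Betti number. Hence there is a nonzero $\Gamma_0$-invariant holomorphic $1$-form $\alpha$ on $\mathbb B^n$. The $\mathrm{PU}(n,1)$-translates of $\alpha$ span every holomorphic cotangent space, because the action is transitive with irreducible isotropy representation. The commensurator of $\Gamma_0$ is dense, so finitely many translates of $\alpha$ by its elements span at all points of a compact fundamental domain for $\Gamma_0$. They are fixed by some finite index normal subgroup $\Gamma\leq\Gamma_0$. The space of $\Gamma$-invariant holomorphic $1$-forms is preserved by $\Gamma_0$, so it spans at every point. Thus the Albanese map of $\mathbb B^n/\Gamma$ is an immersion.

An immersion of a compact manifold has finite fibers, so Theorem~\ref{thm:AF} gives $\edim(\Gamma)\leq n$. The reverse inequality follows from (E2) and (E4). For products, apply the same argument to a product of these manifolds, using the K\"unneth formula for the lower bound.
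\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $e_d$ be the common ergodic dimension of the lattices in $\SO(d,1)$. Propositions~\ref{prop:odometer} and~\ref{prop:120} give $e_4\leq2$.

For every $d$ there are a torsion-free cocompact lattice $\Gamma<\mathrm{Isom}(\HH^d)$ and $\Gamma$-orbits of hyperplanes $\mathcal H_1,\dots,\mathcal H_r$ with the following properties. Each $\mathcal H_j$ is locally finite and consists of pairwise disjoint hyperplanes, each of these hyperplanes is acted on cocompactly by its stabilizer, and the complement of all the hyperplanes has bounded components. One takes a standard arithmetic lattice and enough rational hyperplanes, and then passes to a finite index subgroup using separability of their stabilizers; see \cite{BHW11}.

We show by downward induction on $j$ that the stabilizer of each component $P$ of $\HH^d\setminus\bigcup(\mathcal H_1\cup\dots\cup\mathcal H_j)$ has ergodic dimension at most $e_{d-1}+1$. For $j=r$ the stabilizer is trivial. For $j<r$, the hyperplanes in $\mathcal H_{j+1}$ cut the convex set $P$ in the pattern of a tree, on which the stabilizer of $P$ acts. We subdivide this tree to remove inversions. The original vertices have stabilizers covered by the induction hypothesis. The stabilizers of edges and of new vertices lie in lattices of $\mathrm{Isom}(\HH^{d-1})$. So Proposition~\ref{prop:trees} completes the step. The case $j=0$ gives $e_d\leq e_{d-1}+1$, and hence $e_d\leq d-2$ for $d\geq4$.

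If $d=2n$, then $e_d\geq n$ by (E2) and (E4). If $d=2n+1$, then $\beta_n(\Gamma)=0$, while a hyperplane stabilizer has $\beta_n\neq0$. So $e_d\geq n+1$ by (E3).
\end{proof}

\subsection{From towers to measurable complexes}\label{sec:odometer}

\begin{proof}[Proof of Proposition~\ref{prop:odometer}]
By (T2), we can inductively choose finite simplicial complexes $L_m$ of dimension at most $q$ and homotopy equivalences $h_m\colon L_m\to W_m$ such that $L_{m+1}$ contains $L_m\times\{0,1\}^k$ as a subcomplex and
\begin{equation}\label{eq:compatible}
h_{m+1}(\ell,\eps)=h_m(\ell)+2^m\eps.
\end{equation}
Let $X=\Z_2^k$, where $\Z_2$ denotes the $2$-adic integers, with its Haar probability measure. For $x\in X$ put
\[
A_m(x):=\{a\in\Z^k:a\equiv x\bmod 2^m\},\qquad L_m(x):=L_m\times A_m(x),\qquad W_m(x):=\bigcup_{a\in A_m(x)}(W_m+a).
\]
By (T1), $W_m(x)$ is a locally finite disjoint union of compact sets. Hence $(\ell,a)\mapsto h_m(\ell)+a$ is a homotopy equivalence $L_m(x)\to W_m(x)$.

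Every element of $A_m(x)$ can be written uniquely as $a+2^m\eps$ with $a\in A_{m+1}(x)$ and $\eps\in\{0,1\}^k$. Therefore $W_m(x)\subseteq W_{m+1}(x)$, and $(\ell,a+2^m\eps)\mapsto((\ell,\eps),a)$ embeds $L_m(x)$ as a subcomplex of $L_{m+1}(x)$. By \eqref{eq:compatible}, the homotopy equivalences fit together into a map
\[
h_x\colon L(x):=\bigcup_mL_m(x)\longrightarrow V.
\]

For $r\in\N$ and large $m$, (T1) shows that $F^{-1}([-r,r]^k)\subseteq W_m(x)$ with probability at least $(1-(2r+1)2^{-m})^k$. These events increase with $m$. So for a.e.\ $x$, every compact subset of $V$ lies in some $W_m(x)$. For such $x$, the homotopy groups of $V$ and of $L(x)$ are the direct limits of those of $W_m(x)$ and of $L_m(x)$, and the same holds for $\pi_0$. Thus $h_x$ is a weak homotopy equivalence.

Let $\Gamma=\pi_1M$ and let $\rho\colon\Gamma\to\Z^k$ be induced by $f$. A lift of $f$ to the universal cover $\widetilde M$ defines a map $p\colon\widetilde M\to V$ that covers a component of $V$ and satisfies $p(\gamma y)=p(y)+\rho(\gamma)$. Define
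\[
K_x:=\{(\ell,y)\in L(x)\times\widetilde M:h_x(\ell)=p(y)\}.
\]
This is a covering space of a union of components of $L(x)$, and hence a simplicial complex of dimension at most $q$. A weak equivalence pulls back along a covering map to a weak equivalence. Since $\widetilde M$ is contractible, so is $K_x$ for a.e.\ $x$.

It remains to check equivariance and measurability. Let $\Gamma$ act on $X$ by $\gamma x=x+\rho(\gamma)$. Name each vertex of $K_x$ by the quadruple $(m,v,a,y)$, where $m$ is the first stage at which its image in $L(x)$ appears, $(v,a)\in L_m(x)$ is that image, and $p(y)=h_m(v)+a$. The set $\mathcal V$ of all possible names is countable, and $\Gamma$ acts freely on it by $\gamma(m,v,a,y)=(m,v,a+\rho(\gamma),\gamma y)$. By construction $K_{\gamma x}=\gamma K_x$. A simplex of $K_x$ that comes from stage $m$ also belongs to $K_{x'}$ whenever $x'\equiv x\bmod2^m$. So $\{x:\sigma\in K_x\}$ is open for every finite $\sigma\subseteq\mathcal V$.
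\end{proof}

\subsection{Towers in complex manifolds}\label{sec:stein}

We keep the hypotheses of Proposition~\ref{prop:stein}, so that $k=2g$. The map $F\colon V\to\C^g$ is proper and holomorphic with finite fibers. Hence $V$ is Stein \cite[Chapter V, \S1]{GR79} and carries a smooth strictly psh function $\psi_0$. (If $f$ is an immersion, as in Theorem~\ref{thm:complex}, one can simply take $\psi_0=|F|^2$.) For $U\subseteq\C^g$ write $V_U:=F^{-1}(U)$.

Let $U=(0,a)^k$ be an open cube in our real coordinates $z_1,\dots,z_k$. Given a compact subset of $U$, there is a smooth convex exhaustion $v\geq0$ of $U$ that vanishes on it. To get one, compose $\sum_j(z_j^{-1}+(a-z_j)^{-1})$ with a suitable convex nondecreasing function. Convex functions are psh, and $\psi_0$ is bounded on $V_U$, so $v\circ F+\psi_0$ is a strictly psh exhaustion of $V_U$.

The key point is that such exhaustions can be extended across real hyperplanes.

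\begin{lemma}\label{lem:patch}
Let $U'$ be obtained from the open cube $U$ by removing finitely many real affine hyperplanes. Let $\phi$ be a smooth strictly psh exhaustion of $V_{U'}$. Then there is a smooth strictly psh exhaustion $\Psi$ of $V_U$ such that $\{\Psi\leq0\}=\{\phi\leq0\}$ and $\Psi=\phi$ near this set.
\end{lemma}

\begin{proof}
Let $D:=\{\phi\leq1\}$, a compact subset of $V_{U'}$. Write the hyperplanes as $\{\operatorname{Re}\ell_j=0\}$ with $\ell_j\colon\C^g\to\C$ complex affine. Choose $\delta>0$ such that $|\operatorname{Re}\ell_j|\geq\delta$ on $F(D)$ for all $j$.

Let $b(t)=\exp(-1/(\delta^2-t^2))$ for $|t|<\delta$, and $b(t)=0$ otherwise. We have $b''\geq0$ near $\pm\delta$, and $b$ is bounded away from $0$ on the rest of $(-\delta,\delta)$. So $b''+\lambda^2b\geq0$ for large $\lambda$, which says that $t+is\mapsto b(t)e^{\lambda s}$ is subharmonic. Choose $v$ as above vanishing on $F(D)$, and put
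\[
w:=v+\sum_jb(\operatorname{Re}\ell_j)\,e^{\lambda\operatorname{Im}\ell_j}.
\]
This is a smooth nonnegative psh exhaustion of $U$. It vanishes on $F(D)$ and is positive on $U\setminus U'$. Hence for some $\eta>0$ the set $\{w\leq\eta\}$ is a compact subset of $U'$. The open set $\Omega:=\{w\circ F<\eta\}$ contains $D$ and has compact closure in $V_{U'}$.

Consider the strictly psh exhaustion $\Psi_1:=C\,w\circ F+\psi_0-C'$ of $V_U$. Choose first $C'$ and then $C>0$ so large that
\begin{enumerate}
\item[(a)] $\Psi_1\leq\phi-1$ on $D$;
\item[(b)] $\Psi_1\geq1$ on $\{w\circ F\geq\eta/2\}$, and $\Psi_1\geq\phi+1$ on $\Omega\cap\{w\circ F\geq\eta/2\}$.
\end{enumerate}
This is possible because $w\circ F=0$ on $D$ and $\phi$ is bounded on $\Omega$.

Let $\rmax$ be a regularized maximum \cite[Lemma I.5.18]{Dem}. It is a smooth function on $\R^2$ with $\rmax\geq\max$, with equality when the arguments differ by at least $1$, and it takes pairs of smooth strictly psh functions to smooth strictly psh functions. Define $\Psi:=\rmax(\phi,\Psi_1)$ on $\Omega$ and $\Psi:=\Psi_1$ elsewhere. By (b), the two formulas agree near the boundary of $\Omega$. Thus $\Psi$ is smooth and strictly psh, and it is an exhaustion because $\Psi\geq\Psi_1$. By (a), $\Psi=\phi$ on $D$. Finally, $\Psi\geq\phi>1$ on $\Omega\setminus D$, and $\Psi\geq1$ outside $\Omega$ by (b).
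\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stein}]
Let $U_m:=(0,2^m)^k$. We construct smooth strictly psh exhaustions $\phi_m$ of $V_{U_m}$, each having $0$ as a regular value, such that the sets $W_m:=\{\phi_m\leq0\}$ form an $n$-tower.

Suppose $\phi_m$ is given. The set $U':=\bigsqcup_\eps(U_m+2^m\eps)$ is $U_{m+1}$ with $k$ real hyperplanes removed. The translates of $\phi_m$ define a strictly psh exhaustion $\phi$ of $V_{U'}$ with $\{\phi\leq0\}=W_m^+$. Let $\Psi$ be given by Lemma~\ref{lem:patch}, and note that $0$ is a regular value of $\Psi$. Choose a regular value $c>0$ so large that $\{\Psi\leq c\}$ contains the compact set $F^{-1}([1,2^{m+1}-1]^k)$. Put $\phi_{m+1}:=\Psi-c$. Then $W_{m+1}$ satisfies (T1).

After a $C^2$-small perturbation with compact support in $\{0<\Psi<c\}$, the function $\Psi$ is Morse on $\{0\leq\Psi\leq c\}$. It is still strictly psh and has the same sublevel sets at $0$ and $c$. All its critical points in this region have index at most $n$. By Morse theory \cite[\S3]{Mil63} and Lemma~\ref{lem:cells}, $W_m^+\subseteq W_{m+1}$ is an $n$-extension.

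To start the induction, apply the same Morse argument to a positive strictly psh exhaustion $\Psi$ of $V_{U_0}$, whose sublevel set at $0$ is empty.
\end{proof}

\subsection{A tower in dimension four}\label{sec:120}

Let $K$ be a finite flag complex with vertex set $K^0$. Write $\St(v)$ for the set consisting of $v\in K^0$ and its neighbors. Define
\[
R_K:=\{t\in[0,1]^{K^0}:\{v:0<t_v<1\}\text{ is empty or a simplex of }K\}.
\]
This is a connected nonpositively curved cube complex with all vertex links isomorphic to $K$. Its fundamental group is the commutator subgroup of the right-angled Coxeter group of $K$. If $K$ is dual to the boundary of a compact right-angled polytope in $\HH^d$, then $R_K$ is homeomorphic to a closed hyperbolic $d$-manifold; see \cite{Dav08}. We need two cases. The icosahedron $I$ is dual to the right-angled dodecahedron. The $600$-cell, whose vertex links are icosahedra, is dual to the right-angled $120$-cell in $\HH^4$.

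The hyperplanes of $R_K$ are indexed by the pairs $(v,\eta)$ with $v\in K^0$ and $\eta\in\{0,1\}^{K^0\setminus\St(v)}$:
\[
\Sigma_{v,\eta}:=\{t\in R_K:t_v=1/2\text{ and }t\text{ extends }\eta\}\cong R_{\Lk(v)}.
\]
Define a continuous map $f^K_{v,\eta}\colon R_K\to\R/\Z$ by letting $f^K_{v,\eta}(t)=t_v$ if $0<t_v<1$ and $t$ extends $\eta$, and $f^K_{v,\eta}(t)=0$ otherwise. Together these give a map $f^K\colon R_K\to\R^k/\Z^k$, where $k$ is the number of hyperplanes. Let $\rho_K\colon\pi_1R_K\to\Z^k$ be the induced homomorphism.

\begin{lemma}\label{lem:free}
The kernel of $\rho_I$ is a free group.
\end{lemma}

\begin{proof}
We first find a fibered class that factors through $\rho_I$, using the method of states and moves from \cite{JNW21}. Label the vertices of $I$ by triples $(i,s,t)$ with $i\in\Z/3\Z$ and $s,t\in\{\pm1\}$, so that the five neighbors of $(i,s,t)$ are
\[
(i,-s,t),\qquad(i+1,t,\pm1),\qquad(i-1,\pm1,s).
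\]
Here $(i,s,t)$ is the $i$-th cyclic shift of the vector $(0,s,t(1+\sqrt5)/2)$. The six pairs $P_{i,s}:=\{(i,s,1),(i,s,-1)\}$ partition the vertices, and each consists of two nonadjacent vertices. For $v=(i,s,t)$ put
\[
T(v):=P_{i,s}\cup P_{i+1,-t}.
\]
This set contains $v$ and none of its neighbors.

Call a set of vertices \textbf{good} if it equals $\{(i,s,\tau_i(s)):i\in\Z/3\Z,\ s=\pm1\}$ for functions $\tau_i\colon\{\pm1\}\to\{\pm1\}$ with $\prod_{i,s}\tau_i(s)=1$. Taking the complement changes six of the signs $\tau_i(s)$, and taking the symmetric difference with some $T(v)$ changes two. So both operations preserve goodness.

Every good set spans a connected subgraph. Indeed, the product condition prevents all three $\tau_i$ from being bijections, so one of them is constant. The chosen vertex of $P_{i,s}$ is adjacent to the chosen vertex of $P_{i+1,\tau_i(s)}$. Following these edges from any starting point, we pass through the constant function and so reach one fixed vertex.

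Fix a good set $A_0$. For a vertex $g\in\{0,1\}^{I^0}$ of $R_I$, let $A_g$ be the symmetric difference of $A_0$ and all the sets $T(v)$ with $g_v=1$. Each $A_g$ is good. Direct the edge in direction $v$ at $g$ away from $g$ if and only if $v\in A_g$. The two endpoints of an edge prescribe the same direction because $v\in T(v)$. Opposite edges of a square are directed in parallel because $v\notin T(u)$ when $u$ is adjacent to $v$. Hence there is a signed sum $\sum\pm f^I_{v,\eta}\colon R_I\to\R/\Z$ that increases along every directed edge. Let $\chi\colon\pi_1R_I\to\Z$ be the homomorphism it induces. Then $\chi$ factors through $\rho_I$.

The signed sum lifts to a function on the universal cover that is affine on cubes and nonconstant on edges. Its ascending and descending links at a vertex above $g$ are spanned by $A_g$ and by its complement, so they are nonempty and connected. By Bestvina--Brady Morse theory \cite[Theorem 4.1]{BB97}, $\chi$ is nonzero and has finitely generated kernel. Since $R_I$ is a closed hyperbolic $3$-manifold, Stallings' fibration theorem \cite{Sta62} shows that $\ker\chi$ is the fundamental group of a closed surface.

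For nonadjacent $u,v\in I^0$, the loop of four edges in the directions $u,v,u,v$ crosses four distinct hyperplanes. Its image under $\rho_I$ is therefore nonzero and supported on coordinates of the form $(u,\cdot)$ and $(v,\cdot)$. Applying this to $P_{0,1}$ and $P_{0,-1}$ shows that the image of $\rho_I$ has rank at least $2$. So $\ker\rho_I$ has infinite index in the surface group $\ker\chi$, and is free.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:120}]
Let $K$ be the boundary of the $600$-cell, $M=R_K$, and $f=f^K$.

We claim that $\rho_K$ has free kernel on $\pi_1\Sigma$ for every hyperplane $\Sigma=\Sigma_{v,\eta}$. Identify $\Lk(v)$ with $I$ and $\Sigma$ with $R_I$, and let $(u,\theta)$ index a hyperplane of $R_I$. Define $\eta'$ on $K^0\setminus\St(u)$ to agree with $\theta$ on the neighbors of $v$ and with $\eta$ elsewhere. Then $f^K_{u,\eta'}$ restricts on $\Sigma$ to $f^I_{u,\theta}$. So the kernel in question is contained in $\ker\rho_I$, and Lemma~\ref{lem:free} proves the claim. Equivalently, every hyperplane of the cube complex $V$ has free fundamental group.

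The map $F$ sends each cube of $V$ isometrically onto a cube of the standard cubulation of $\R^k$. Set $W_m:=F^{-1}([0,2^m-1]^k)$. Then (T1) holds and $W_0$ is a finite set. To verify (T2), put $J:=[0,2^{m+1}-1]$ and $J':=J\setminus(2^m-1,2^m)$, and define
\[
Y_j:=F^{-1}\big(J^j\times(J')^{k-j}\big),\qquad0\leq j\leq k.
\]
Thus $Y_0=W_m^+$ and $Y_k=W_{m+1}$. The space $Y_j$ is obtained from $Y_{j-1}$ by attaching $Z\times[0,1]$ along $Z\times\{0,1\}$, where
\[
Z:=F^{-1}\big(J^{j-1}\times\{2^m-\tfrac12\}\times(J')^{k-j}\big).
\]

Each component of $Z$ is a finite subcomplex of a hyperplane of $V$. Since $Z$ is the preimage of a product set, a cube of that hyperplane lies in $Z$ as soon as all its edges at one corner do. So $Z$ is locally convex in the hyperplane. Its components are therefore aspherical and $\pi_1$-injective \cite[Proposition II.4.14]{BH99}. By the claim, their fundamental groups are free of finite rank, so $Z$ is homotopy equivalent to a finite graph $Z_0$.

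Consequently, $Y_j$ is homotopy equivalent, relative to $Y_{j-1}$, to $Y_{j-1}$ with $Z_0\times[0,1]$ attached along $Z_0\times\{0,1\}$. This adds only cells of dimension at most $2$. By Lemma~\ref{lem:cells}, each inclusion $Y_{j-1}\subseteq Y_j$ is a $2$-extension, and hence so is $W_m^+\subseteq W_{m+1}$.
\end{proof}

\subsection{Gluing along a tree}\label{sec:trees}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
For a representative $c$ of each orbit of vertices and edges of the tree, choose a $\Gamma_c$-invariant random contractible complex of the assumed dimension, with vertices in a countable free $\Gamma_c$-set. Place an independent translated copy at every element of the orbit of $c$. This gives pairwise disjoint random complexes $K^u$ and $K^e$, indexed by the vertices $u$ and edges $e$ of the tree. Their joint law is $\Gamma$-invariant, and their vertices lie in a countable free $\Gamma$-set.

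Fix an edge $e$ and an endpoint $u$. By induction on dimension, we attach to $K^u\sqcup K^e$ a simplicial mapping cone $C_\sigma$ of dimension at most $\dim\sigma+1$ for each simplex $\sigma$ of $K^e$. We require both
\[
B_\sigma:=K^u\cup\partial\sigma\cup\bigcup_{\tau\subsetneq\sigma}C_\tau\qquad\text{and}\qquad B_\sigma\cup\sigma\cup C_\sigma
\]
to be contractible. If this holds for all proper faces $\tau$ of $\sigma$, then adding the sets $\tau\cup C_\tau$ to $K^u$ in order of dimension never changes the homotopy type. So $B_\sigma$ is contractible, and $B_\sigma\cup\sigma$ is homotopy equivalent to a sphere of dimension $\dim\sigma$. We let $C_\sigma$ be the cone of a simplicial homotopy equivalence from a triangulated sphere to $B_\sigma\cup\sigma$. This completes the induction.

There are countably many candidates for this simplicial map, and contractibility of a countable complex is a Borel condition. Since $\Gamma$ is torsion-free, it acts freely on the possible triples $(e,u,\sigma)$. We may therefore take the first suitable candidate for one triple in each orbit and extend equivariantly, naming the new vertices by elements of $\{(e,u,\sigma)\}\times\N$. The result is a measurable $\Gamma$-complex of dimension at most $q+1$.

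Let $N_u$ be the union of $K^u$, the complexes $K^e$ for the edges $e$ at $u$, and the cones attached for these pairs $(e,u)$. As above, the inclusion $K^u\subseteq N_u$ is a homotopy equivalence. Moreover, $N_u\cap N_{u'}$ equals $K^e$ if $e$ joins $u$ to $u'$, and is empty if $u,u'$ are distinct and nonadjacent. A union of contractible complexes glued along contractible subcomplexes in the pattern of a tree is contractible.
\end{proof}

\section{Implications for discrete subgroups}\label{sec:discrete}

Inducing from a lattice produces a random contractible complex that is invariant under the whole ambient Lie group. Corollary~\ref{cor:discrete} follows by restricting this invariance to a subgroup.

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
Let $G$ be $\SU(n,1)$ or $\SO(4,1)$ and let $\Gamma<G$ be a lattice. Let $(K_x)_{x\in X}$ be a contractible measurable $\Gamma$-complex of dimension $n$ or $2$, respectively. We may assume that $\mathcal V=\Gamma\times\N$. Let $\Omega$ be the quotient of $G\times X$ by the relation $(g,x)\sim(g\gamma^{-1},\gamma x)$. It carries a $G$-invariant probability measure. Assign to $\omega=[g,x]$ the complex $K'_\omega:=gK_x$, whose vertices lie in $G\times\N$. This assignment is well defined and $G$-equivariant.

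Let $\Lambda<G$ be discrete, and choose a Borel set $D\subseteq G$ with $G=\bigsqcup_{\lambda\in\Lambda}\lambda D$. By the Lusin--Novikov theorem, the vertices of $K'_\omega$ in $D\times\N$ can be given distinct natural numbers as labels, measurably in $\omega$. Rename a vertex $v$ of $K'_\omega$ in $\lambda D\times\N$ as $(\lambda,j)$, where $j$ is the label of $\lambda^{-1}v$ in $K'_{\lambda^{-1}\omega}$. This gives a contractible measurable $\Lambda$-complex on $\Lambda\times\N$ of the same dimension.
\end{proof}

Two questions remain open. First, we do not determine the ergodic dimension of lattices in $\SO(d,1)$ for $d\geq6$, although Theorem~\ref{thm:real} suggests the value $\lceil d/2\rceil$. Second, our towers use actions with a profinite factor, whereas the bound $d-1$ of \cite{CGMT} holds for every free pmp action. We do not know whether the complexes in Theorem~\ref{thm:complex} can be obtained as a factor of i.i.d.\ when $n\geq2$.

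\end{document}
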